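\documentclass[a4paper]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{enumerate}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\newcommand{\Zf}{{\mathbb Z}}
\newcommand{\Rf}{{\mathbb R}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\lcm}{\mathrm{lcm}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title{Approximate Recurrences and the Inverse Littlewood Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We determine the rough structure of the sets $A$ of $N$ integers whose
  exponential sum has $L^1$-norm at most $K \log N$.
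  Our tool is a class of integer sequences which satisfy a linear
  recurrence up to an error that is small in mean square.

  \smallskip

  Every such set $A$ has the following properties.

  \smallskip

  (1) Apart from $N^\eps$ points, its indicator function is a signed sum
  of $O_{K,\eps}(1)$ arithmetic progressions.

  \smallskip

  (2) It contains $99\%$ of an arithmetic progression of length
  $\Omega_K(N)$, so its additive energy is $\Omega_K(N^3)$.
  It contains all of an arithmetic progression of length $N^{\Omega_K(1)}$.
\end{abstract}


\section{Introduction}

We study the finite sets of integers for which Littlewood's conjecture
on exponential sums is tight up to a constant factor.
Arithmetic progressions have this property, and so has anything
obtained by adding and subtracting a few of them.
The inverse Littlewood problem, see \cite{Green2014,BG2026},
asks for a description of all such sets.
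We show that, up to a small number of points, there are no other examples.

\medskip

Put $e(x) = \exp(2\pi i x)$. For a function $g$ on $\Zf$, write
$\widehat{g}(x) = \sum_n g(n) e(nx)$.
Norms refer to counting measure on $\Zf$ and to Lebesgue measure on $\Rf/\Zf$.
A {\it progression} is a finite arithmetic progression of integers, possibly a single point.
The {\it additive energy} of two finite sets is
$E(X,Y) = \sum_z |X \cap (Y+z)|^2$, and $E(X) = E(X,X)$.
A progression $P$ with $N \geq 2$ terms has $\|\widehat{1_P}\|_1 = \Theta(\log N)$.
Littlewood conjectured that no set of this size has a norm of smaller order.

\begin{Theorem}[Konyagin \cite{Konyagin1981}; McGehee, Pigno, and Smith \cite{MPS1981}]
  Every set $A$ of $N$ integers satisfies $\|\widehat{1_A}\|_1 = \Omega(\log N)$.
\end{Theorem}

Now suppose that $\|\widehat{1_A}\|_1 \leq K \log N$.
H\"older's inequality gives $E(A) \geq N^3/(K \log N)^2$.
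Dissociated subsets of $A$ have size $O(K^2 \log^3 N)$. This goes back
to Zygmund and Pichorides, see Bedert \cite{Bedert2025}, who applied it to sum-free sets.
Sets with a multidimensional structure are treated in
\cite{Petridis2013,Hanson2021,BM2026}, and multiplicative functions in \cite{BK2026}.
The closest earlier result that we know of is the following.

\begin{Theorem}[Bloom and Green \cite{BG2026}]\label{thm:BG}
  Let $A$ be a set of $N$ integers with $\|\widehat{1_A}\|_1 \leq K \log N$,
  where $N$ is large in terms of $K$ and $k$.
  Then $A$ has a subset $A'$ with $|A'| \geq N^{0.99}$ and
  $|A'+A'| = O(K^{O(1)}|A'|)$, and $A$ contains a progression of length $k$.
\end{Theorem}

Our main result describes the whole set.

\begin{Theorem}[Inverse Littlewood Theorem]\label{thm:main}
  For all $K \geq 1$ and $0 < \eps < 1$ there is a number $J$ with the following property.
  Let $A$ be a set of $N \geq 2$ integers with $\|\widehat{1_A}\|_1 \leq K \log N$.
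  Then there are $l \leq J$ progressions $P_1, \ldots, P_l$, each with at most $2N$ terms,
  and signs such that
  \[
    \Big\| 1_A - \sum_{i=1}^{l} \pm 1_{P_i} \Big\|_1 \leq N^\eps.
  \]
  Moreover, $|P_1| \geq N/J$ and $|A \cap P_1| \geq (1-\eps)|P_1|$.
\end{Theorem}

The signs and the error term are both needed, and $J$ has to depend on $\eps$,
see \S\ref{sec:examples}.

\begin{Corollary}\label{cor:main}
  For every $K \geq 1$ there is a $\gamma > 0$ such that every set $A$ of $N \geq 2$ integers
  with $\|\widehat{1_A}\|_1 \leq K \log N$ satisfies the following.
  \begin{enumerate}[(i)]
    \item Some $A' \subseteq A$ has $|A'| \geq \gamma N$ and $|A'+A'| \leq 3|A'|$.
    \item We have $E(A) \geq \gamma N^3$.
    \item The set $A$ contains a progression of length at least $N^\gamma$.
  \end{enumerate}
\end{Corollary}

For fixed $K$ this strengthens both parts of Theorem \ref{thm:BG}.
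Our proof uses compactness, so it gives no explicit value for $J$ or $\gamma$.

\medskip

The plan has a parallel in Ihringer's work on approximately strongly regular graphs
\cite{Ihringer2023}. There the matrix equation of a strongly regular graph is only
assumed up to an error of bounded mean square, and it is played against
the fact that an adjacency matrix equals its own Hadamard square.
We treat the convolution matrix of $1_A$, whose spectrum is the range of
$\widehat{1_A}$, in the same spirit. Our equation is a linear recurrence.
Our entrywise input is that the Hadamard square of an integer sequence
is at least $1$ on its support. No result of \cite{Ihringer2023} is needed.

Let $C \geq 1$ and $\sigma > 0$. Say that a finitely supported function $f\colon \Zf \to \Zf$
is {\it approximately recurrent} with parameters $(C; \sigma)$ if
\[
  f + f * c = h
\]
for some $c, h \in \ell^2(\Zf)$ with the following properties.
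\begin{enumerate}
  \item[(R1)] We have $c(n) = 0$ for $n < 0$, and $\|c\|_2^2 \leq C/\sigma$.
  \item[(R2)] We have $\|h\|_2^2 \leq C\sigma$.
  \item[(R3)] For each $\eta \in (0,1]$ we can write $h = h' + h''$ with
    $\|\widehat{h'}\|_1 \leq C/\eta$ and $\|h''\|_2^2 \leq C\eta\sigma$.
\end{enumerate}

{\medskip \footnotesize
A useful toy example is $A = \{1, \ldots, N\}$, with an integer $\sigma$ much smaller than $N$.
Predict each value of $1_A$ by the mean of the previous $\sigma$ values,
so that $c = -1/\sigma$ on $\{1, \ldots, \sigma\}$ and $c=0$ elsewhere.
The prediction fails at $\sigma$ points next to each end of $A$.\par}

\begin{Proposition}[Recurrence]\label{prop:rec}
  Let $A$, $K$, and $\eps$ be as in Theorem \ref{thm:main}.
  Then $1_A$ is approximately recurrent with parameters $(96K/\eps; \sigma)$
  for some $\sigma$ with $N^{\eps/4} \leq \sigma \leq N^{\eps/2}$.
\end{Proposition}

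The factor $\log N$ has disappeared from the parameter $C$.
We prove Proposition \ref{prop:rec} in \S\ref{sec:bounds}, together with a bound
on integer solutions of recurrences whose error is locally small.

In \S\ref{sec:rec} we describe approximately recurrent sets.
Put $\partial_s g(n) = g(n) - g(n-s)$.
A bounded number of these operators makes the error $h$ locally small,
and they preserve integrality.
The bound from \S\ref{sec:bounds} then shows that they reduce $1_A$ to $O(\sigma)$ points,
however large $A$ is. It remains to undo the differences.

{\medskip \footnotesize
In the toy example one operator is enough, as $\partial_s 1_A$ is supported on
$2s$ points for $1 \leq s \leq \sigma$.\par}

\medskip

Examples follow in \S\ref{sec:examples}, and Corollary \ref{cor:main}
is deduced in \S\ref{sec:app}.


\section{Bounds}\label{sec:bounds}

\subsection{Bounds on the Recurrence}

{\smallskip\footnotesize
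Multiplying by the exponential of a function with one-sided spectrum
is the device of McGehee, Pigno, and Smith \cite{MPS1981}. We use it at a single scale.\par}

\begin{proof}[Proof of Proposition \ref{prop:rec}]
  Put $F = \widehat{1_A}$ and $w(y) = \min(y, 1/y)^{1/2}$, with $w(0)=0$.
  As $\int_0^\infty w(y) \frac{dy}{y} = 4$, we have
  \[
    \int_0^\infty \int_0^1 |F(x)| \, w\big(|F(x)|/\sigma\big) \, dx \, \frac{d\sigma}{\sigma}
    = 4\|F\|_1 \leq 4K \log N.
  \]
  The interval $[N^{\eps/4}, N^{\eps/2}]$ has measure $\frac{\eps}{4}\log N$
  with respect to $d\sigma/\sigma$.
  So it contains a $\sigma$ for which the function $y = |F|/\sigma$ satisfies
  \begin{align}
    \int_0^1 y \, w(y) \, dx \leq \frac{C_0}{\sigma},
    \qquad \text{where } C_0 = \frac{16K}{\eps}. \label{eq:scale}
  \end{align}

  The function $\phi = \log \max(1, y)$ is Lipschitz, so its Fourier series
  $\sum \phi_n e(nx)$ converges absolutely.
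  Put $\psi = \phi_0 + 2\sum_{n > 0} \phi_n e(nx)$ and $Q = \exp(-\psi)$.
  Then $\mathrm{Re}\,\psi = \phi \geq 0$ and $\|\psi\|_2^2 \leq 2\|\phi\|_2^2$,
  and $Q$ has no negative frequencies.
  Define $c$ and $h$ by $\widehat{c} = Q - 1$ and $\widehat{h} = FQ$.
  Then $1_A + 1_A * c = h$.

  We have $|Q - 1| \leq |\psi|$ because $\mathrm{Re}\,\psi \geq 0$.
  Also $(\log y)^2 \leq 3y^{1/2} = 3y\,w(y)$ for $y \geq 1$.
  By \eqref{eq:scale}, $\|c\|_2^2 \leq 6C_0/\sigma$. This is (R1).

  Next, $|\widehat{h}| = \sigma \min(y,1)$ and $\min(y,1)^2 \leq y\,w(y)$. This gives (R2).
  For (R3), let $\widehat{h'}$ and $\widehat{h''}$ be the restrictions of $\widehat{h}$
  to the sets $\{y > \eta^2\}$ and $\{y \leq \eta^2\}$.
  On the first set $\min(y,1) \leq y\,w(y)/\eta$, and on the second set $y^2 \leq \eta\, y\,w(y)$.
  Now apply \eqref{eq:scale}.
\end{proof}

\subsection{A Bound for Integer Solutions}

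An {\it initial segment} of a set of integers consists of its $j$ smallest elements, for some $j$.
By (R1), far fewer than $\sigma$ earlier terms cannot predict a nonzero integer.
Hence, each large and isolated part of an integer solution causes a large error where it begins.

\begin{Lemma}[Integrality Bound]\label{lem:int}
  Let $c$ satisfy (R1) and suppose that $k = \lfloor \sigma/(16C) \rfloor \geq 1$.
  Let $u\colon \Zf \to \Zf$ be finitely supported and put $v = u + u * c$.
  Let $T$ be an initial segment of $\supp(u)$, and let $T_1, \ldots, T_l$ be disjoint subsets of $T$.
  Let $\Delta$ be the sum of $|c(x-y)|$ over all $(x,y) \in T^2$ which lie in none of the sets $T_a^2$.
  Suppose that
  \begin{align*}
    & \|u\|_\infty^2 \, \Delta \leq k/4, && \|v 1_{T_a}\|_2^2 < k/4 \quad \text{for } 1 \leq a \leq l.
  \end{align*}
  Then $|T| \leq \max(k, 4\|v\|_2^2)$.
\end{Lemma}
\begin{proof}
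  We may assume that $|T| \geq k$.
  If some $T_a$ has at least $k$ elements, then let $U$ be the set of its $k$ smallest elements.
  Otherwise, put $U = T$. As $c$ vanishes on the negative integers,
  \begin{align}
    \sum_{x \in U} u(x) v(x) = \|u1_U\|_2^2 + \sum_{x \in U} \sum_{y \in T,\, y \leq x} u(x)u(y)c(x-y).
    \label{eq:test}
  \end{align}
  For a set $X$ with $|X| \leq k$, the inequalities of Young and Cauchy-Schwarz give
  \[
    \sum_{x,y \in X} |u(x)u(y)c(x-y)| \leq \|c\|_2 \|u1_X\|_1 \|u1_X\|_2
    \leq \sqrt{Ck/\sigma}\, \|u1_X\|_2^2 \leq \tfrac14 \|u1_X\|_2^2.
  \]
  We use this with $X = U$ in the first case, and with $X = T_1, \ldots, T_l$ in the second case.
  It shows that the pairs which lie in some $T_a^2$ contribute at most $\frac14\|u1_U\|_2^2$
  in absolute value to the double sum in \eqref{eq:test}.
  The other pairs contribute at most $k/4$.
  Since $u^2 \geq 1$ on $U$, we have $\|u1_U\|_2^2 \geq |U| \geq k$. Therefore,
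  \[
    \|v1_U\|_2 \|u1_U\|_2 \geq \tfrac12 \|u1_U\|_2^2,
  \]
  and so $|U| \leq 4\|v1_U\|_2^2$.
  In the first case this contradicts the hypothesis on $T_a$.
  In the second case it is the assertion.
\end{proof}


\section{Approximately Recurrent Sets}\label{sec:rec}

\subsection{Asymptotic Notation}\label{sec:notation}

Throughout this section we consider a sequence of finite sets $A_\nu$ such that $1_{A_\nu}$ is
approximately recurrent with parameters $(C; \sigma_\nu)$, where $C$ is fixed and $\sigma_\nu \to \infty$.
We fix a nonprincipal ultrafilter on the indices $\nu$ and pass to the ultraproduct,
cf. \cite{Goldblatt1998}.

Thus, an {\it internal} number, set, or function is a sequence of such objects.
A relation between internal objects holds if the set of indices for which it holds
belongs to the ultrafilter. Results on finite sets can be applied index by index.
We drop $\nu$ and write $A$, $\sigma$, $c$, and $h$.
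We write ${}^*\Zf$ for the group of internal integers, and we view
internal sets of integers as subsets of ${}^*\Zf$.

A {\it constant} is an ordinary number, independent of $\nu$.
The words ``finitely many'' always refer to a constant number.
For internal $x, y \geq 0$, write $x = O(y)$ if $x \leq By$ for some constant $B$,
write $x = o(y)$ if $x \leq By$ for every constant $B > 0$,
and write $x = \Theta(y)$ if $x = O(y)$ and $y = O(x)$.
If $x = O(y)$ fails, then $y = o(x)$.
If $x = O(1)$, then $x$ has a real limit $\lim x$ along the ultrafilter.
We will use {\it countable saturation}:
an internal set which is covered by countably many internal sets
is covered by finitely many of them.

Call a subset of ${}^*\Zf$ {\it negligible} if it is covered by countably many
internal sets of size $o(\sigma)$.
By saturation, an internal set of size $\Theta(\sigma)$ is not negligible.
Let $S_1, \ldots, S_m$ be internal sets of size $\Theta(\sigma)$.
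A statement holds for {\it generic} $(s_1, \ldots, s_m) \in S_1 \times \cdots \times S_m$
if it holds whenever each $s_j$ avoids a certain negligible set,
which may depend on $s_1, \ldots, s_{j-1}$.
Countably many statements which hold generically also hold generically together.

Finally, let $\cN$ be the group of internal integer-valued functions $g$ with $\|g\|_1 = O(\sigma)$.

\subsection{Blocks}

We use the following results on finite nonempty sets of integers, see \cite{TV2006},
and \cite{Freiman1973} for (F5).
\begin{enumerate}
  \item[(F1)] (Ruzsa) We have $|X-Y|\,|Z| \leq |X-Z|\,|Z-Y|$.
  \item[(F2)] (Pl\"unnecke, Ruzsa) If $|X-X| \leq M|X|$, then each set
    $\pm X \pm \cdots \pm X$ with $j$ summands has size at most $M^j|X|$.
  \item[(F3)] (Ruzsa) The set $X$ is covered by at most $|X-Y|/|Y|$ translates of $Y-Y$.
  \item[(F4)] (Balog, Szemer\'edi, Gowers) If $E(X) \geq |X|^3/M$, then some $Y \subseteq X$ has
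    $|Y| \geq |X|/M'$ and $|Y-Y| \leq M'|X|$, where $M'$ depends only on $M$.
  \item[(F5)] (Freiman) If $|X+X| \leq 3|X|-4$, then $X$ lies in a progression
    with at most $|X+X|-|X|+1$ terms.
\end{enumerate}

A {\it block} is an internal set $X$ with $|X| = \Theta(\sigma)$ and $|X-X| = O(\sigma)$.
Two blocks $X$ and $Y$ are {\it equivalent} if $|X-Y| = O(\sigma)$.
By (F1), this is an equivalence relation. A {\it class} is an equivalence class of blocks.

\begin{Lemma}\label{lem:blocks}
  \begin{enumerate}[(i)]
    \item A class is closed under translations, finite unions, sums, differences,
      dilations by nonzero constant integers, and passing to internal subsets of size $\Theta(\sigma)$.
    \item For blocks $X$ and $Y$, the number $\max_z |X \cap (Y+z)|$ is $\Theta(\sigma)$
      if they are equivalent, and $o(\sigma)$ otherwise.
  \end{enumerate}
\end{Lemma}
\begin{proof}
  (i) Translates, unions, and subsets are clear.
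  For $X \pm Y$ and $-X$, apply (F2) to the block $X \cup Y$.
  The dilate of $X$ by $a$ is a subset of size $|X|$ of a sum of $|a|$ copies of $X$ or $-X$.

  (ii) The maximum is at least $|X||Y|/|X-Y|$.
  Suppose that it is attained by $Z = X \cap (Y+z)$.
  Then (F1) for $X$, $Y+z$, and $Z$ gives $|X-Y|\,|Z| \leq |X-X|\,|Y-Y| = O(\sigma^2)$.
\end{proof}

The {\it mass} of an internal set $X$ is $\lim \|h1_X\|_2^2/\sigma$,
and its {\it $c$-mass} is $\lim \sigma\|c1_X\|_2^2$. Both are at most $C$.
The mass $\mu(\cX)$ of a class $\cX$ is the supremum of the masses of its blocks.

\begin{Lemma}\label{lem:mass}
  The masses of all classes add up to at most $C$.
\end{Lemma}
\begin{proof}
  Let $|Z| = o(\sigma)$. By (R3), $\|h1_Z\|_2 \leq (C/\eta)|Z|^{1/2} + (C\eta\sigma)^{1/2}$
  for every constant $\eta \in (0,1]$, so $Z$ has mass $0$.
  By Lemma \ref{lem:blocks}(ii), blocks from distinct classes meet in such sets.
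  Now use (R2).
\end{proof}

Call a class {\it heavy} if its mass is at least $\kappa = 1/(100C)$, and {\it light} otherwise.
There are finitely many heavy classes, and only countably many classes have positive mass.

\begin{Lemma}\label{lem:group}
  For each class $\cX$ there is a subgroup $H(\cX)$ of ${}^*\Zf$ with the following properties.
  \begin{enumerate}[(i)]
    \item It is a union of countably many blocks of $\cX$.
    \item Each block of $\cX$ splits into finitely many internal sets
      which lie in distinct cosets of $H(\cX)$.
    \item If an internal subset $Z$ of a block of $\cX$ is disjoint from $H(\cX)$,
      then its mass and its $c$-mass are $0$.
  \end{enumerate}
\end{Lemma}
\begin{proof}
  As $\cX$ is closed under finite unions, it contains blocks $X_1 \subseteq X_2 \subseteq \cdots$
  whose masses and $c$-masses tend to the respective suprema over $\cX$.
  Let $H(\cX)$ be the union of all sets $\pm X_n \pm \cdots \pm X_n$ with finitely many summands.
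  This is a subgroup, and (i) holds.
  By (F3), each block of $\cX$ is covered by finitely many translates of $X_1 - X_1$.
  Grouping these translates by their cosets gives (ii).
  In (iii), the set $Z \cup X_n$ is a disjoint union and a block of $\cX$. Let $n$ tend to infinity.
\end{proof}

\subsection{Almost Periods}

{\smallskip\footnotesize
Sampling frequencies to find almost periods is an idea of Croot, {\L}aba, and Sisask \cite{CLS2013}.
The combination of (F4), almost periods, and integrality also occurs in the
quantitative idempotent theorem of Green and Sanders \cite{GS2008}.\par}

\begin{Lemma}\label{lem:periods}
  Let $\cX$ be a class and let $\eta \in (0,1)$ be a constant.
  Then there is a block $S \in \cX$ such that $\|(\partial_s h)1_Y\|_2^2 \leq \eta\sigma$
  for all $s \in S$ and all $Y \in \cX$.
\end{Lemma}
\begin{proof}
  Put $\delta = \eta/64$. Choose $X \in \cX$ of mass at least $\mu(\cX) - \delta$.
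  Then $\|h1_{Y \setminus X}\|_2^2 \leq 2\delta\sigma$ for all $Y \in \cX$.
  Put $W = X + (X-X)$ and $W' = W + (X-X)$. These are blocks.
  If $s \in X-X$ and $n \notin W$, then neither $n$ nor $n-s$ lies in $X$. Hence,
  \begin{align}
    \|(\partial_s h)1_{Y \setminus W}\|_2 \leq 2\sqrt{2\delta\sigma} \leq 3\sqrt{\delta\sigma}.
    \label{eq:outside}
  \end{align}

  By (R3), $h = h' + h''$ with $\|h''\|_2^2 \leq \delta\sigma$ and $M = \|\widehat{h'}\|_1 = O(1)$.
  If $M = 0$, put $p = 0$. Otherwise, draw $x_1, \ldots, x_d$ independently
  with density $|\widehat{h'}|/M$ and put
  \[
    p(n) = \frac{M}{d} \sum_{i=1}^d \frac{\widehat{h'}(x_i)}{|\widehat{h'}(x_i)|} \, e(-nx_i).
  \]
  Then $p(n)$ has mean $h'(n)$ and variance at most $M^2/d$.
  As $|W'| = O(\sigma)$, for a large constant $d$ some choice of the $x_i$ gives
  $\|(p - h')1_{W'}\|_2^2 \leq \delta\sigma$.
  Thus, $\|(h - p)1_{W'}\|_2 \leq 2\sqrt{\delta\sigma}$.

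  Choose a constant $\theta > 0$ with $M^2\theta^2|W| \leq \delta\sigma$.
  By the pigeonhole principle, $X$ has an internal subset $X_0$ of size $\Theta(\sigma)$
  on which each of the $d$ functions $n \mapsto e(nx_i)$ varies by at most $\theta$.
  Put $S = X_0 - X_0 \in \cX$. For $s \in S$ we have $\|\partial_s p\|_\infty \leq M\theta$, so
  \[
    \|(\partial_s h)1_W\|_2 \leq 2\|(h-p)1_{W'}\|_2 + M\theta|W|^{1/2} \leq 5\sqrt{\delta\sigma}.
  \]
  Together with \eqref{eq:outside}, this is the assertion.
\end{proof}

\subsection{Iterated Differences}

The next result transfers the information on $h$ to the set $A$.
Taking $m$ differences creates $2^m$ translates of the error,
and these might add up in a light class.
A generic choice of the differences keeps them apart.

\begin{Proposition}[Small Differences]\label{prop:diff}
  There are finitely many pairwise inequivalent blocks $S_1, \ldots, S_m$, where $m \geq 0$, such that
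  $\partial_{s_1} \cdots \partial_{s_m} 1_A \in \cN$
  for generic $(s_1, \ldots, s_m) \in S_1 \times \cdots \times S_m$.
\end{Proposition}
\begin{proof}
  Let $\cX_1, \ldots, \cX_m$ be the heavy classes.
  Choose $S_j \in \cX_j$ by Lemma \ref{lem:periods} with $\eta = 4^{-m}\kappa$.
  For $I \subseteq \{1, \ldots, m\}$, put $s_I = \sum_{j \in I} s_j$. We require that
  \begin{align}
    s_I - s_{I'} \notin H(\cX) \quad \text{whenever $I \neq I'$ and $0 < \mu(\cX) < \kappa$.}
    \label{eq:generic}
  \end{align}
  These are countably many conditions, and each holds generically.
  Indeed, let $j$ be the largest index in which $I$ and $I'$ differ.
  Then $s_j$ has to avoid a coset of $H(\cX)$ which is determined by $s_1, \ldots, s_{j-1}$.
  This coset meets $S_j$ in a negligible set by Lemma \ref{lem:group}(i) and Lemma \ref{lem:blocks}(ii).

  Put $u = \partial_{s_1} \cdots \partial_{s_m} 1_A$ and $v = \partial_{s_1} \cdots \partial_{s_m} h$. Then
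  \begin{align*}
    & v = u + u * c, && \|u\|_\infty \leq 2^m, && \|v\|_2^2 \leq 4^m C\sigma.
  \end{align*}
  Suppose that $u \notin \cN$. Then $\supp(u)$ has an initial segment $T$
  of size $\lceil R\sigma \rceil$, where $R = 4^{m+1}C + 1$.
  We will find subsets $T_a$ of $T$ which satisfy the hypotheses of Lemma \ref{lem:int}.
  As $|T| > \max(k, 4\|v\|_2^2)$, this will be a contradiction.

  \medskip

  First we define the $T_a$. Let $\delta > 0$ be a constant which is small in terms of $C$ and $m$.
  An internal subset of $T$ with energy greater than $\delta\sigma^3$ has at least $\delta^{1/3}\sigma$ elements.
  By (F4), it contains a block of size at least $\delta'\sigma$,
  where $\delta' > 0$ depends only on $\delta$ and $R$.
  Remove such blocks from $T$ for as long as possible, and merge those which are equivalent.
  We obtain a partition
  \[
    T = Y_0 \cup Y_1 \cup \cdots \cup Y_r
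  \]
  into finitely many internal sets, where $E(Y_0) \leq \delta\sigma^3$
  and $Y_1, \ldots, Y_r$ are pairwise inequivalent blocks.
  Split each $Y_i$ with $i \geq 1$ according to Lemma \ref{lem:group}(ii) for its class.
  Let $T_1, \ldots, T_l$ be all the resulting sets.

  \medskip

  Next we bound $\Delta$. For $X, Y \subseteq T$, two applications of the Cauchy-Schwarz inequality give
  \begin{align}
    \sum_{x \in X,\, y \in Y} |c(x-y)| \leq \|c1_{X-Y}\|_2 \, E(X,Y)^{1/2}
    \leq \|c\|_2 \big(E(X)E(Y)\big)^{1/4}. \label{eq:cross}
  \end{align}
  Three kinds of pairs contribute to $\Delta$.
  As $E(T) \leq |T|^3$, the pairs with an entry in $Y_0$ contribute at most
  $2C^{1/2}\delta^{1/4}(R+1)^{3/4}\sigma$.
  For distinct $i, i' \geq 1$, Lemma \ref{lem:blocks}(ii) gives $E(Y_i, Y_{i'}) = o(\sigma^3)$,
  so $Y_i \times Y_{i'}$ contributes $o(\sigma)$.
  Lastly, let $T_a$ and $T_b$ be distinct parts of one block $Y_i \in \cX$.
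  Then $T_a - T_b$ lies in the block $Y_i - Y_i$ and is disjoint from $H(\cX)$.
  So its $c$-mass is $0$, and $T_a \times T_b$ contributes $o(\sigma)$
  by the first inequality in \eqref{eq:cross}.
  Hence, $4^m\Delta \leq k/4$ if $\delta$ is small enough.

  \medskip

  It remains to bound $v$ on $T_a$. Let $T_a \subseteq Y_i \in \cX$.
  Suppose that $\cX = \cX_j$ is heavy.
  The function $v$ is a signed sum of $2^{m-1}$ translates of $\partial_{s_j} h$,
  and all translates of $Y_i$ belong to $\cX_j$.
  By the choice of $S_j$, we have $\|v1_{T_a}\|_2^2 \leq 4^{m-1}\eta\sigma \leq \kappa\sigma$.
  Now suppose that $\cX$ is light. We have
  \[
    \|v1_{T_a}\|_2 \leq \sum_I \|h1_{T_a - s_I}\|_2.
  \]
  If $\mu(\cX) = 0$, then all the sets $T_a - s_I$ have mass $0$.
  If $\mu(\cX) > 0$, then they lie in distinct cosets of $H(\cX)$ by \eqref{eq:generic}.
  By Lemma \ref{lem:group}(iii), at most one of them has nonzero mass,
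  and this mass is less than $\kappa$.
  In all cases,
  \[
    \|v1_{T_a}\|_2^2 \leq \frac{\sigma}{100C} + o(\sigma) < \frac{k}{4}. \qedhere
  \]
\end{proof}

\subsection{Undoing One Difference}

Call an internal function {\it tame} if it is integer-valued, its values are bounded by a constant,
and its support has an internal lower bound. Its $\ell^1$-norm may be infinite.
For an internal integer $t \geq 1$, let $\cR_t$ be the group of tame functions $\rho$
with $\|\partial_t \rho\|_1 = O(1)$.
These are the signed sums of finitely many indicator functions of rays
$\{b, b+t, b+2t, \ldots\}$. Note that $\cR_t \subseteq \cR_{at}$ for each constant integer $a \geq 1$.

Let $L_t$ be the block $\{t, 2t, \ldots, \lfloor \sigma \rfloor t\}$.
Two progressions with differences $t$ and $t'$ and at most $n$ terms each
have at most
\begin{align}
  1 + n \cdot \frac{\min(t,t')}{\lcm(t,t')} \label{eq:meet}
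\end{align}
common points. Together with Lemma \ref{lem:blocks}, this shows that
\begin{align}
  \text{$L_t$ and $L_{t'}$ are equivalent if and only if $\lcm(t,t') = O(\min(t,t'))$.}
  \label{eq:lcm}
\end{align}

\begin{Lemma}\label{lem:one}
  Let $g$ be tame and let $S$ be a block. Suppose that $\partial_s g \in \cN$ for generic $s \in S$.
  Then $g \in \cN$, or $g \in \cR_t + \cN$ for some $t$ such that $L_t$ is equivalent to $S$.
\end{Lemma}
\begin{proof}
  Suppose that $g \notin \cN$, and put $d(s) = \|\partial_s g\|_1$.
  Then $d(-s) = d(s)$ and $d(s+s') \leq d(s) + d(s')$.
  By saturation, there is a positive internal integer $D = O(\sigma)$
  such that $S' = \{s \in S : d(s) \leq D\}$ has size $\Theta(\sigma)$.
  Put $V_0 = S' \cup (-S') \cup \{0\}$ and $V_{i+1} = V_i + V_i$.
  On $V_i$ we have $d \leq D_i$, where $D_i = 2^i D$.

  Let $i$ be a constant, and let $n_i$ be the number of positive elements of $V_i$.
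  As $g$ is bounded and $g \notin \cN$, the set $\supp(g)$ has an initial segment of size $2D_i$.
  For $x$ in this segment, $g(x-s) \neq 0$ holds for fewer than $2D_i$ values $s > 0$.
  For all other $s > 0$ we have $|\partial_s g(x)| \geq 1$.
  Summing $d(s)$ over the positive $s \in V_i$, we find that $D_i n_i \geq 2D_i(n_i - 2D_i)$.
  Hence, $|V_i| = 2n_i + 1 \leq 9 \cdot 2^i D$.

  As $|V_0| = \Theta(\sigma)$, there is a constant $i$ with $|V_{i+1}| \leq \frac52|V_i|$.
  The set $V_i$ is symmetric and contains $0$, so the shortest progression containing it
  has the form $\{-\ell t, \ldots, \ell t\}$ with difference $t$.
  By (F5), $2\ell + 1 \leq \frac32|V_i| + 1$. Thus, $|V_i| \geq \frac43\ell$ and $\ell = \Theta(\sigma)$.
  This progression contains $S'$, so $L_t$ is equivalent to $S$.
  For $0 \leq j \leq \ell/3$, the sets $V_i$ and $V_i + jt$ lie in a common progression
  with at most $\frac73\ell + 1 < 2|V_i|$ terms, so they meet. Hence,
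  \begin{align}
    d(jt) \leq 2D_i = O(\sigma) \qquad \text{for } 0 \leq j \leq \ell/3. \label{eq:line}
  \end{align}

  Put $w = \lfloor \ell/6 \rfloor$.
  Cut each residue class modulo $t$ into segments $I$ of $w$ consecutive terms,
  and let $I'$ be the segment which follows $I$.
  Define $\rho$ on $I$ to be an integer median of the values of $g$ on $I$. Then $\rho$ is tame.
  A median minimizes the sum of the absolute deviations, so by \eqref{eq:line},
  \[
    \|g - \rho\|_1 \leq \frac1w \sum_I \sum_{x \in I} \sum_{y \in I'} |g(x) - g(y)|
    \leq \frac1w \sum_{j=1}^{2w-1} d(jt) = O(\sigma).
  \]
  As $\rho$ is constant on each segment,
  \[
    w\|\partial_t \rho\|_1 = \|\partial_{wt} \rho\|_1 \leq d(wt) + 2\|g-\rho\|_1 = O(\sigma).
  \]
  Hence, $\rho \in \cR_t$.
\end{proof}

\subsection{Undoing Several Differences}

Let $G_t = \{nt : |n| = O(\sigma)\}$. This is a subgroup of ${}^*\Zf$,
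and it is a union of countably many blocks equivalent to $L_t$.
Put $\Gamma_t = {}^*\Zf/G_t$.
For $\rho \in \cR_t$, define an element of the group ring of $\Gamma_t$ by
\[
  \beta_t(\rho) = \sum_b \partial_t\rho(b) \, [b] \in \Zf[\Gamma_t].
\]
The map $\beta_t$ is additive and surjective, and $\beta_t(\partial_s \rho) = (1 - [s])\beta_t(\rho)$.

\begin{Lemma}\label{lem:kernel}
  The kernel of $\beta_t$ is $\cR_t \cap \cN$.
\end{Lemma}
\begin{proof}
  The cosets of $G_t$ divide the finite set $\supp(\partial_t\rho)$ into clusters.
  The coefficients of $\beta_t(\rho)$ are the sums of $\partial_t\rho$ over the clusters.
  Each cluster lies in one residue class modulo $t$ and spans $O(\sigma)$ terms of it.
  The number of terms between two consecutive clusters of a residue class,
  or after its last cluster, is not $O(\sigma)$.
  On such a stretch, $\rho$ is the sum of the coefficients of the preceding clusters of that residue class.
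  So $\rho \in \cN$ if and only if all these partial sums vanish.
\end{proof}

\begin{Proposition}\label{prop:undo}
  Let $g$ be tame, and let $S_1, \ldots, S_m$ be finitely many pairwise inequivalent blocks.
  Suppose that $\partial_{s_1} \cdots \partial_{s_m} g \in \cN$ for generic $(s_1, \ldots, s_m)$.
  Then $g \in \cR_{t_1} + \cdots + \cR_{t_r} + \cN$ for some $r \leq m$,
  where $L_{t_1}, \ldots, L_{t_r}$ are equivalent to distinct blocks among $S_1, \ldots, S_m$.
\end{Proposition}
\begin{proof}
  We use induction on $m$. The case $m=0$ is trivial.
  For $s = (s_1, \ldots, s_{m-1})$, put
  \begin{align*}
    & D_s = \partial_{s_1} \cdots \partial_{s_{m-1}}, && \pi_s = (1 - [s_1]) \cdots (1 - [s_{m-1}]).
  \end{align*}
  Call $t$ {\it admissible} if $L_t$ is equivalent to $S_m$.
  For generic $s$, Lemma \ref{lem:one} applies to $D_s g$ and $S_m$.
  If no $t$ is admissible, then $D_s g \in \cN$ for generic $s$, and induction finishes the proof.
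  So fix an admissible $t_0$. Then, for generic $s$,
  \begin{align}
    D_s g \in \cR_t + \cN \quad \text{for some admissible $t$.} \label{eq:rays}
  \end{align}
  Here $t$ may depend on $s$. By \eqref{eq:lcm}, the least common multiple of finitely many
  admissible numbers is admissible, and it is a constant multiple of each of them.
  So we can always use one $t$ for finitely many functions.

  Call a finite list of elements of ${}^*\Zf$ {\it independent}
  if no nontrivial combination of its entries with constant integer coefficients lies in $G_{t_0}$.
  By \eqref{eq:lcm}, the same then holds for $G_t$ whenever $t$ is admissible.
  If $s$ is chosen generically and then $s'$ is chosen generically,
  the combined list $(s, s')$ is independent.
  To see this, consider one of the countably many combinations.
  Let $a$ be its last nonzero coefficient, belonging to an entry $x \in S_j$ with $j < m$.
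  Then $ax$ has to avoid a coset of $G_{t_0}$ which is determined by the earlier entries.
  The dilate of $S_j$ by $a$ is not equivalent to $L_{t_0}$,
  so by Lemma \ref{lem:blocks}(ii) only a negligible set of $x$ is excluded.

  \medskip

  Fix $s$ and $s'$ such that $(s,s')$ is independent and both satisfy \eqref{eq:rays}.
  Choose an admissible $t$ and $\rho, \rho' \in \cR_t$ such that $D_s g - \rho$ and $D_{s'}g - \rho'$ lie in $\cN$.
  Then $D_{s'}\rho - D_s\rho' \in \cN$. By Lemma \ref{lem:kernel},
  \[
    \pi_{s'} \beta_t(\rho) = \pi_s \beta_t(\rho').
  \]
  The entries of $s$ and $s'$ freely generate an abelian subgroup $\Lambda$ of $\Gamma_t$.
  So $\Zf[\Lambda]$ is a ring of Laurent polynomials, and $\Zf[\Gamma_t]$ is a free module over it.
  This ring has unique factorization, and $\pi_s$ and $\pi_{s'}$ are coprime in it.
  Hence, $\pi_s$ divides $\beta_t(\rho)$.
  Choose $\tau \in \cR_t$ with $\beta_t(\rho) = \pi_s\beta_t(\tau)$.
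  By Lemma \ref{lem:kernel}, $D_s(g - \tau) \in \cN$.

  Now let $s''$ be any tuple which satisfies \eqref{eq:rays}.
  Then $D_{s''}(g - \tau) - \rho'' \in \cN$ for some admissible $t''$ and some $\rho'' \in \cR_{t''}$.
  Applying $D_s$ shows that $D_s\rho'' \in \cN$, so $\pi_s\beta_{t''}(\rho'') = 0$.
  As $s$ is independent, $\pi_s$ is not a zero divisor in $\Zf[\Gamma_{t''}]$.
  Thus, $\rho'' \in \cN$.
  We have shown that $D_{s''}(g-\tau) \in \cN$ for generic $s''$.
  Apply the induction hypothesis to $g - \tau$.
\end{proof}

\subsection{The Inverse Theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
  Suppose that the assertion fails for some $K$ and $\eps$.
  For each positive integer $\nu$, let $A_\nu$ be a counterexample for $J = \nu$, and put $N_\nu = |A_\nu|$.
  Single points are progressions, so $N_\nu > \nu$.
  Proposition \ref{prop:rec} puts us in the setting of \S\ref{sec:notation},
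  with $C = 96K/\eps$ and $\sigma = o(N^\eps)$.

  By Proposition \ref{prop:diff} and Proposition \ref{prop:undo},
  \[
    1_A = \rho_1 + \cdots + \rho_r + g,
  \]
  where $g \in \cN$, $\rho_i \in \cR_{t_i}$, and the blocks $L_{t_i}$ are pairwise inequivalent.
  Replace all these functions by $0$ to the right of $\max A$. The equation remains true.
  Now $\rho_i$ is a combination of finitely many pairwise disjoint progressions with difference $t_i$,
  with nonzero constant integer coefficients.
  Thus, $1_A - g$ is a signed sum of finitely many progressions, and $\|g\|_1 = o(N^\eps)$.

  Let $P_1$ be a longest one of them. Then $N = O(|P_1|)$.
  Say that $P_1$ occurs in $\rho_1$ with coefficient $a$.
  By \eqref{eq:meet} and \eqref{eq:lcm}, each progression of $\rho_2, \ldots, \rho_r$
  meets $P_1$ in $o(|P_1|)$ points.
  Hence, $1_A$ takes the value $a$ at all but $o(|P_1|)$ points of $P_1$.
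  It follows that $a = 1$, that $|A \cap P_1| \geq (1-\eps)|P_1|$, and that $|P_1| \leq 2N$.

  So the conclusion of the theorem holds, with one constant $J$,
  for all $\nu$ in some member of the ultrafilter.
  This member contains some $\nu \geq J$, which is a contradiction.
\end{proof}


\section{Examples}\label{sec:examples}

By the triangle inequality, a signed sum of $J$ progressions with at most $2N$ terms each
has an exponential sum of norm $O(J \log N)$.
Here are three sets of this kind which show the limits of our results.

\begin{enumerate}[(i)]
  \item {\it Signs are needed.}
  Let $q$ be a large prime, and let $A$ consist of the numbers in $\{1, \ldots, q^2\}$
  which are not divisible by $q$. Here $K = O(1)$. Let $\eps < \frac12$.
  A progression with at most $N^\eps$ points outside $A$ has $O(qN^\eps) = o(N)$ terms.
  So boundedly many progressions with positive signs do not suffice.

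  \item {\it The error term is needed, and $J$ depends on $\eps$.}
  Fix $l$, and let $n$ be large. Let $A$ be the union of one interval of length $n^l$
  and $l$ intervals of length $n$, with gaps larger than $2Nn$.
  Here $K = O(1)$, independently of $l$.
  A progression with at most $2N$ terms can have two points in only one of the short intervals.
  So fewer than $l$ such progressions leave an error of at least $n - l$.
  This exceeds $N^\eps$ if $\eps < 1/l$.

  \item {\it The exponent in Corollary \ref{cor:main}(iii) depends on $K$.}
  Fix $l$, let $x$ be large, and take distinct primes $p_1, \ldots, p_l \in [x, 2x]$.
  Let $A$ consist of the numbers in $\{1, \ldots, p_1 \cdots p_l\}$ which are divisible by no $p_i$.
  By inclusion and exclusion, $K = O(2^l)$.
  If a progression in $A$ has at least two terms, then some $p_i$ does not divide its difference.
  So it has fewer than $2x = O(N^{1/l})$ terms.
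\end{enumerate}


\section{Some Applications}\label{sec:app}

In this section we apply Theorem \ref{thm:main} with $\eps = \frac14$.
Asymptotic notation has its usual meaning, with $K$ fixed and $N \to \infty$.

\subsection{Small Doubling and Energy}

\begin{proof}[Proof of Corollary \ref{cor:main}(i) and (ii)]
  Put $A' = A \cap P_1$. Then $|A'| \geq \frac34|P_1| \geq \frac{3N}{4J}$ and
  $|A'+A'| \leq 2|P_1| \leq 3|A'|$.
  By the Cauchy-Schwarz inequality, $E(A) \geq |A'|^4/|A'+A'| \geq \frac13|A'|^3$.
\end{proof}

\subsection{Long Progressions}

\begin{proof}[Proof of Corollary \ref{cor:main}(iii)]
  Any two integers form a progression, so we may assume that $N$ is large.
  Identify $P_1$ with an interval of integers by an affine map.
  Call a point of $P_1$ {\it bad} if $1_A$ differs there from $\sum \pm 1_{P_i}$,
  or if it is an endpoint of one of the progressions $P_i \cap P_1$.
  There are at most $N^{1/4} + 2J$ bad points.
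  Cut $P_1$ into intervals of length $\lfloor N^{1/2} \rfloor$ and one shorter remainder.
  The remainder and the intervals with a bad point cover $O(N^{3/4})$ points.
  So one of the intervals, say $I$, has no bad point and satisfies $|A \cap I| \geq \frac12|I|$.
  On $I$, the function $1_A$ is a signed sum of at most $J$ residue classes.

  Put $\theta = 1/(4J)$ and $\ell = \lfloor N^{\theta/2} \rfloor$.
  Call one of these residue classes {\it sparse} if its modulus exceeds $N^\theta$.
  Let $d \leq N^{1/4}$ be the product of the other moduli.
  For $x \in I$, consider $P(x) = \{x, x+d, \ldots, x + (\ell-1)d\}$.
  The number of $x$ for which $P(x)$ leaves $I$ or meets a sparse class is at most
  \[
    d\ell + J\ell\big(|I|N^{-\theta} + 1\big) = o(|I|).
  \]
  Choose $x \in A \cap I$ which is not one of these.
  Each term of the signed sum is constant on $P(x)$. Hence, $P(x) \subseteq A$.
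\end{proof}


\section{Future Work}

The main shortcoming of Theorem \ref{thm:main} is that $J$ is not explicit.
How does it grow with $K/\eps$?
In particular, can the constant in Corollary \ref{cor:main}(ii)
be taken to be a fixed power of $1/K$, in line with Theorem \ref{thm:BG}?

\smallskip

Lemma \ref{lem:int} and Lemma \ref{lem:one} rely on the ordering of $\Zf$.
So our method says nothing about dense subsets of $\Zf/p\Zf$,
and it would be interesting to find a substitute for initial segments there.

\smallskip

The strong form of Littlewood's conjecture asserts that progressions
minimize $\|\widehat{1_A}\|_1$ among the sets of a given size.
Theorem \ref{thm:main} applies to every minimizer, which may help with this problem.


\end{document}
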